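\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\len}{len}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\stack}[2]{\left[\begin{smallmatrix}#1\\#2\end{smallmatrix}\right]}

\begin{document}
\title[Smith and Frobenius forms for small treewidth]{Smith and Frobenius forms of matrices of small treewidth in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a matrix with $n$ rows and columns in total, whose entries are $b$-bit integers or polynomials of degree less than $b$ over a field. Suppose that the graph of $A$ comes with a tree decomposition $\mathcal T$ of width $k$. We give a randomized algorithm that finds the Smith normal form of $A$ in $\Ot(k|\mathcal T|+k^{\omega-1}nb)$ bit operations or field operations, respectively, where $\omega$ is the exponent of matrix multiplication. No assumption is made on the rank or the invariant factors. Thus matrices of bounded treewidth are classified up to integral equivalence, and up to similarity, in nearly linear time. For planar graphs we obtain sandpile groups and Frobenius forms in time $O(n^{1.69})$.
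\end{abstract}
\maketitle

\section{Introduction}

This paper is about diagonalizing a matrix by elementary operations when division is not available. Let $R$ be $\Z$ or $\F[x]$, where $\F$ is a field. Invertible row and column operations over $R$ turn any matrix $A$ into a diagonal matrix whose nonzero entries satisfy $s_1\mid s_2\mid\cdots$. This is the \emph{Smith form} of $A$, and the $s_i$ are its \emph{invariant factors}. They determine the rank and, up to a unit, the determinant. Over $\Z$ they classify the abelian group presented by $A$, which is how integral homology and sandpile groups are computed. For a square matrix $M$ over $\F$, the invariant factors of $xI-M$ give the \emph{Frobenius form} of $M$, its canonical form under similarity.

The \emph{graph} of $A=(a_{ij})$ has a vertex for each row and each column, with row $i$ adjacent to column $j$ when $a_{ij}\ne0$. We write $n$ for its number of vertices. Elimination over a field is well understood when this graph has a given tree decomposition of width $k$. Fomin et al.~\cite{Fomin} achieved $O(k^3n)$ field operations. F\"urer, Hoppen and Trevisan achieved $O(k^2n)$, first for diagonalizing a symmetric matrix by congruence~\cite{FHT} and later for Gaussian elimination in general~\cite{FHT2}. Solomonik~\cite{Sol} obtained factorizations in $O(k^{\omega-1}n)$ operations. Here $\omega\in(2,3]$ is any feasible exponent for matrix multiplication, and one may take $\omega<2.372$~\cite{Alman}. Related results include nested dissection over arbitrary fields~\cite{AY} and a nearly linear algorithm for the characteristic polynomial of a tree~\cite{Furer}.

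Much less is known about invariant factors. For dense nonsingular matrices with entries of size $b$, they can be found in time $\Ot(n^\omega b)$~\cite{Sto03,BLS20,BLS23}, where $\Ot$ hides factors polylogarithmic in $n$ and $b$. For sparse matrices, Giesbrecht's algorithm for the integer Smith form takes essentially cubic time~\cite{Gie01}, and Villard's algorithm for the Frobenius form takes $\Ot(n^{2.5})$ operations~\cite{Vil}. Recently, Giesbrecht~\cite{Gie26} went below the dense bound for sparse Smith forms modulo the square of a prime. We know of no earlier subquadratic bound for the full Smith form, even at bounded treewidth. We show that it costs no more than elimination over a field, up to logarithmic factors.

\begin{theorem}\label{main}
Let $A$ be a matrix whose entries are integers of at most $b$ bits, or polynomials in $\F[x]$ of degree less than $b$. Given the nonzero entries of $A$ and a tree decomposition $\mathcal T$ of width $k\ge1$ of its graph, algorithm \texttt{SmithDiagonal} finds the Smith form of $A$, with probability at least $1-1/n$, in time
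\[
\Ot(k|\mathcal T|+k^{\omega-1}nb).
\]
Time is measured in bit operations over $\Z$, and in field operations over $\F[x]$.
\end{theorem}

For $k=n$ this is the dense bound. Any improvement of the exponent of $k$ would therefore test singularity of dense matrices faster than $n^\omega$. The algorithm returns the diagonal only, and not the transforming matrices.

There are two obstacles to the dynamic programming used over fields. First, intermediate numbers have $\Theta(n)$ bits, so even linearly many ring operations may take quadratic time. Second, a diagonal entry found in a subtree cannot be output and forgotten, because a single later relation can change all such entries.

As in~\cite{FHT}, each node of the tree sends a \emph{box} to its parent. Our box has a long diagonal part with short entries, and a dense part of order $O(k)$ that encodes the few large invariant factors implicitly. The main new tool is a splitting lemma (Lemma~\ref{split}), which lets us add $k$ relations to a diagonal presentation and diagonalize it again in nearly linear time. Its role resembles that of the secular equation in Cuppen's eigenvalue algorithm~\cite{Cuppen}. A second tool compresses the dense part without lattice reduction. It builds on partial linearization~\cite{GSSV} and on the outer product adjoint formula~\cite{Sto15,BLS23}.

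Before turning to the proof, we record some applications. The \emph{underlying graph} of a square matrix $M$ joins distinct $i,j$ when $m_{ij}\neq0$ or $m_{ji}\neq0$.

\begin{corollary}
The following hold with high probability. In {\rm(a)--(c)}, a tree decomposition of width $k$ with $O(n)$ nodes is given for the graph named.
\begin{itemize}
\item[(a)] The Frobenius form of an $n\times n$ matrix over $\F$ (underlying graph) can be found in $\Ot(k^{\omega-1}n)$ operations. This gives the minimal polynomial and decides similarity of two such matrices.
\item[(b)] The integral homology, torsion included, of a simplicial complex with $n$ simplices (Hasse diagram) can be found in $\Ot(k^{\omega-1}n)$ bit operations.
\item[(c)] Whether a system $yA=v$ with $b$-bit integer coefficients (graph of $A$) has an integer solution can be decided in $\Ot(k^{\omega-1}nb)$ bit operations.
\item[(d)] The sandpile group of a simple planar graph on $n$ vertices, and the Frobenius form of an $n\times n$ matrix with planar underlying graph, can be found in time $\Ot(n^{(\omega+1)/2})$.
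\end{itemize}
\end{corollary}

\begin{proof}
For (a), doubling each bag gives a decomposition of the graph of $xI-M$. For (b), use the boundary matrices. For (c), appending the row $v$ raises the width by at most one. The system is solvable exactly when this preserves the invariant factors, since a surjection between isomorphic finitely generated modules is injective. For (d), the separator theorem~\cite{LT} gives a decomposition of width $O(\sqrt n)$, and the sandpile group is the torsion of the cokernel of the Laplacian.
\end{proof}

Section~\ref{prelim} fixes notation and passes from tree decompositions to presentations of modules. Section~\ref{alg} gives the algorithm, and Section~\ref{ex} shows its two main steps on small inputs. Theorem~\ref{main} follows from Sections~\ref{corr} and~\ref{time}, which treat correctness and running time. Two auxiliary lemmas are proved in the appendices.

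\section{Tree decompositions and presentations}\label{prelim}

Let $\K$ be the fraction field of $R$. We write $|a|$ for the usual absolute value over $\Z$. Over $\F[x]$ we put $|a|=2^{\deg a}$ and $|0|=0$. Both extend multiplicatively to $\K$. The \emph{length} of $a\in R$ is $\len a=1+\log\max\{1,|a|\}$, with logarithms in base $2$. The length of a matrix is the largest length of an entry. Arithmetic and extended gcds in length $\beta$ take time $\Ot(\beta)$.

Fix an even number $\eta\geq6$ of order $(nb)^{c_0}$, where $c_0$ is a large constant, and put $\ell=b+\log\eta$. Let $\Omega$ be $\{1,\dots,\eta\}$ over $\Z$, and a set of $\eta$ elements of $\F$ over $\F[x]$. A field that is too small is replaced by an extension of degree $O(\log\eta)$, which does not change the Smith form. A \emph{random combination} has independent uniform coefficients from $\Omega$. Distinct elements of $\Omega$ differ by at least $1$ in absolute value, and no residue class modulo a prime contains more than half of $\Omega$. A \emph{random prime} is drawn from a set of at least $\eta$ primes of length $O(\log\eta)$; over $\F[x]$ it is $x-\alpha$ with $\alpha\in\Omega$.

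A matrix $P$ with $c$ columns \emph{presents} the module $\coker P=R^c/\langle\text{rows of }P\rangle$. Its columns are \emph{generators} and its rows are \emph{relations}. For a torsion module $H$, let $|H|$ be the absolute value of the product of its invariant factors. A \emph{chain} is a module $\bigoplus_{i=1}^\nu R/(s_i)$, where $s_1\mid\dots\mid s_\nu$ are nonzero nonunits. Its summands are its \emph{blocks}, and its \emph{exponent} is $s_\nu$, or $1$ if $\nu=0$. Elements of a chain are stored with reduced coordinates. Trivial blocks are dropped whenever they arise.

A \emph{frame} of a finitely generated module $M$ is a list $w$ of elements that form a basis of $M\otimes\K$. Each element of $M$ has \emph{coordinates} in $\K$ with respect to $w$. If a second frame $w'$ has coordinate matrix $\Gamma$, then
\begin{equation}\label{index}
|M/\langle w'\rangle|=|M/\langle w\rangle|\cdot|\det\Gamma|.
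\end{equation}
Indeed, $|M/\langle w\rangle|$ is the size of the torsion submodule times the absolute determinant of $w$ in a basis of the free quotient.

A \emph{tree presentation of width $k$} is a presentation arranged on a rooted binary tree. Each node $t$ owns a set $B_t$ of at most $k$ generators, and at most $k$ relations. These relations involve only generators owned by $t$ or its children. We write $M_t$ for the module presented by the subtree rooted at $t$, and $n_t$ for the number of nodes of that subtree. The tree presentation is \emph{nonsingular} if its whole matrix is square and nonsingular. The next lemma is proved in Appendix~\ref{appA}.

\begin{lemma}\label{reduce}
Within the time bound of Theorem~\ref{main}, and with failure probability at most $1/(2n)$, computing the Smith form of $A$ reduces to computing those of $O(\log(nb))$ nonsingular tree presentations. Each has width $k'=O(k+\log\eta)$, length $O(\ell)$, $O(1+n/k')$ nodes and depth $O(\log n)$.
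\end{lemma}

We use two known results on dense matrices.

\begin{fact}[Storjohann and Mulders~\cite{SM}; Storjohann~\cite{Sto00}]\label{mod}
Let $0\ne a\in R$ and let $G$ be an $r\times c$ matrix reduced modulo $a$. In time $\Ot((r+c)r^{\omega-1}\len a)$ one can find a basis of $\{y\in R^r:yG\equiv0\bmod a\}$ of length at most $\len a$, and solve a consistent system $G\Phi\equiv C\pmod a$ with $r$ right-hand sides. If $r=c$, the same time suffices for the Smith form of $G$ over $R/(a)$ with invertible transforming matrices.
\end{fact}

The first two tasks are done with the Howell form. A wide matrix reduces to a square one by repeatedly replacing $2r$ columns by $r$ columns with the same span, storing each transformation.

\begin{fact}\label{massager}
Let $D\in R^{c\times c}$ be nonsingular and of length $\beta$. A Las Vegas algorithm finds, in expected time $\Ot(c^\omega\beta)$, its Smith form $\Sigma=\diag(s_1,\dots,s_c)$ and a matrix $V$ such that $u\mapsto uV$ induces an isomorphism $\coker D\to\bigoplus_iR/(s_i)$. Column $i$ of $V$ is reduced modulo $s_i$.
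\end{fact}

Over $\Z$, the matrix $V$ is the Smith massager of Birmpilis, Labahn and Storjohann~\cite{BLS20,BLS23}. Over $\F[x]$, with $\F$ of at least polynomial size, the result is due to Storjohann~\cite{Sto03} and to Gupta and Storjohann~\cite{GS,Gupta}; see also~\cite{Neiger} and~\cite[Section~1]{NV}.

We need a two-sided version as well. Over $\Z$ it is the outer product adjoint formula of~\cite{BLS23}. Appendix~\ref{appB} derives it from Fact~\ref{massager} for both rings.

\begin{lemma}\label{twosided}
In the setting and time bound of Fact~\ref{massager}, one can also find a matrix $Z$, with row $i$ reduced modulo $s_i$, such that $D^{-1}-V\Sigma^{-1}Z$ has entries in $R$.
\end{lemma}

\section{The Algorithm}\label{alg}

By Lemma~\ref{reduce}, we may work with a nonsingular tree presentation, whose width we again call $k$. Its relations are independent. Hence the rank $\rho_t$ of $M_t$ is the number of generators minus the number of relations in the subtree. The module $M_t/\langle B_t\rangle$ is a quotient of the module at the root, so it is torsion. Therefore $B_t$ spans $M_t\otimes\K$, and $\rho_t\le k$.

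The \emph{box} of $t$ describes an isomorphism
\[
M_t\cong L_t\oplus\coker P_t.
\]
It consists of a chain $L_t$, a matrix $P_t$ and the images of the elements of $B_t$. At the top level, the algorithm is as follows.

\begin{quote}
\texttt{SmithDiagonal}. Apply Lemma~\ref{reduce}. On each resulting presentation, run \texttt{MakeBox} at every node, children before parents. At the root, $P_t$ is square and nonsingular. Find its invariant factors by Fact~\ref{massager} and \texttt{Sort} them together with $L_t$.
\end{quote}

The boxes have the following properties, which we prove in Section~\ref{corr}.

\begin{lemma}\label{box}
Except with probability $O((n+k)/\eta)$, every node $t$ produces a correct box with the following properties.
\begin{itemize}
\item[(a)] $P_t$ has independent rows and at most $4k$ columns, and $\rho_t$ of its generators form a frame $w_t$. Coordinates in this frame have absolute value at most $1$ for the generators of $P_t$, and at most $2k$ for the elements of $B_t$.
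\item[(b)] The number $\Delta_t=|M_t/\langle w_t\rangle|$ satisfies $\log\Delta_t=O(kn_t\ell)$.
\item[(c)] The exponent of $L_t$, the matrix $P_t$ and the images of $B_t$ have length $\Ot(n_t\ell)$.
\end{itemize}
\end{lemma}

\texttt{MakeBox} relies on four procedures. Each replaces a module by an isomorphic one and carries along a list of \emph{marked} elements.

\medskip\noindent\textbf{Sort.}
The input is a direct sum of cyclic torsion modules. If $d=\gcd(a,a')=ua+u'a'$, then
\[
(y,y')\mapsto\bigl(y+y',\ (uay'-u'a'y)/d\bigr)
\]
is an isomorphism $R/(a)\oplus R/(a')\to R/(d)\oplus R/(aa'/d)$. Use it as the comparator of Batcher's sorting network~\cite{Batcher}. This sorts the valuations at every prime at once, so the output is a chain.

\medskip\noindent\textbf{Split.}
The input is a nonzero $m\in R$ and a module
\[
N=(L\oplus E)/\langle(g_i,G_i):1\le i\le r\rangle,\qquad E=\bigoplus_{j=1}^cR/(e_j).
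\]
Here $L$ is a chain with $mL=0$, and $m$ divides every $e_j$. We allow $e_j=0$. The $G_i$ are the rows of a matrix $G\in R^{r\times c}$.

Find a matrix $K$ whose rows are a basis of $\{y\in R^r:yG\equiv0\bmod m^2\}$. Define matrices $C$, $G'$ and $\Phi$ over $R$ by
\begin{equation}\label{CG}
C=m^2K^{-1},\qquad G'=KG/m^2,\qquad G\Phi\equiv C\pmod{m^2}.
\end{equation}
Next, call \texttt{Quotient} (below) to turn
\[
N_0=\bigl(L\oplus(R/(m^3))^r\bigr)/\langle(g_i,C_i):1\le i\le r\rangle
\]
into a chain. In this call, mark the standard generators $\gamma_1,\dots,\gamma_r$ of $(R/(m^3))^r$ and the $L$-components of the marked elements of $N$. Write $N_0=S\oplus T$, where $S$ consists of the blocks whose modulus divides $m$. Let $\pi_S$ and $\pi_T$ be the projections. The output is $S\oplus N'$, where
\[
N'=(T\oplus E)/\langle(-\pi_T\gamma_i,\,G'_i):1\le i\le r\rangle.
\]
Marked elements are transformed by
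\begin{equation}\label{iso}
(l,u)\longmapsto\bigl(\pi_S(l,u\Phi),\ (\pi_T(l,0),u)\bigr).
\end{equation}

\medskip\noindent\textbf{Quotient.}
The input is a chain $\bigoplus_{i=1}^\nu R/(s_i)$ with $r\ge1$ additional relations. The output is the quotient, as a chain.

If $\nu\le8r$, compute a Smith form with transforms modulo $s_\nu$. Otherwise put $j=\lfloor\nu/2\rfloor$ and $m=s_j$. Let $L$ consist of the first $j$ blocks and $E$ of the others, and call \texttt{Split}. Then \texttt{Sort} $T\oplus E$ and call \texttt{Quotient} on $N'$. Finally, \texttt{Sort} the result together with $S$.

\medskip\noindent\textbf{Compress.}
The input is a nonsingular matrix $D=\stack PW$ of order $O(k)$. The $\rho\le k$ rows of $W$ thus form a frame $w$ of $U=\coker P$. We require that $U/\langle w\rangle$ has at most $2k$ nonunit invariant factors. At most $k$ generators are marked, and their coordinates must have absolute value at most $2k$.

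Compute $\Sigma,V,Z$ by Lemma~\ref{twosided}. Put $\lambda=\lceil1+(\log|\det D|)/k\rceil$, and let $X$ be $2^\lambda$ or $x^\lambda$, according to the ring. For each nonunit $s_i$, let
\[
s_i=\sum_{0\le j<J_i}s_{ij}X^j
\]
be its expansion in base $X$. Let $z_i$ consist of the last $\rho$ entries of row $i$ of $Z$. Let $f_{ij}\in\K^\rho$ be the entrywise fractional part of $X^jz_i/s_i$; over $\F[x]$ this means the strictly proper part.

The new generators are the frame $w$ and elements $h_{ij}$ for $0\le j<J_i$. The new relations are
\begin{equation}\label{newrel}
\begin{aligned}
Xh_{ij}-h_{i,j+1}&=(Xf_{ij}-f_{i,j+1})\cdot w\qquad(0\le j<J_i-1),\\
\textstyle\sum_js_{ij}h_{ij}&=\textstyle\bigl(\sum_js_{ij}f_{ij}\bigr)\cdot w.
\end{aligned}
\end{equation}
For a marked generator with index $a$ and coordinates $\tau$, expand $V_{ai}=\sum_jv_{ij}X^j$ in base $X$. The generator is rewritten as
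\begin{equation}\label{newmark}
\textstyle\sum_{i,j}v_{ij}h_{ij}+\bigl(\tau-\sum_{i,j}v_{ij}f_{ij}\bigr)\cdot w.
\end{equation}

The fractions $f_{ij}$ and $\tau$ are too long to write down. We will see, however, that the coefficients of $w$ in \eqref{newrel} and \eqref{newmark} lie in $R$ and have absolute value at most $5k|X|$. We recover them from their residues modulo $Q$. Here $Q$ is the least power with $|Q|>10k|X|$ of a random prime that does not divide $\det D$.

\medskip\noindent\textbf{MakeBox.}
Let $t$ have children $t_1,t_2$. A missing child has an empty box.
\begin{enumerate}
\item \texttt{Sort} $L_{t_1}\oplus L_{t_2}$ into a chain $L$. Let $R^c$ be free on $B_t$ and the generators of $P_{t_1}$ and $P_{t_2}$. Substitute the images of $B_{t_1}$ and $B_{t_2}$ into the relations of $t$, and append the rows of $P_{t_1}$ and $P_{t_2}$. This gives
\[
M_t=(L\oplus R^c)/\langle(g_i,G_i):1\le i\le r\rangle.
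\]
\item Let $W$ have as rows $\rho_t$ random combinations of $B_t$. Let $m'$ be the $(k+1)$st largest invariant factor of $\stack GW$, or $1$ if $c\le k$. Let $m$ be $m'$ times the exponent of $L$.
\item Call \texttt{Split} with this $m$ and $E=R^c$, obtaining $M_t\cong S\oplus N'$. Set $L_t=S$.
\item \texttt{Compress} $N'$, with frame $W$ and marked generators $B_t$, to obtain $P_t$.
\end{enumerate}

\section{Example}\label{ex}

We first run \texttt{Split} with $m=2$ on
\[
N=(\Z/2\oplus\Z/2\oplus\Z/8\oplus\Z/32)/\langle(1,1,2,4)\rangle.
\]
The first two blocks form $L$, and $G=(2,4)$. We get $K=C=2$, $G'=(1,2)$ and $\Phi=(1,0)^{\mathsf T}$. In
\[
N_0=(\Z/2\oplus\Z/2\oplus\Z/8)/\langle(1,1,2)\rangle,
\]
the second generator can be eliminated. The first spans $S=\Z/2$, and $\gamma_1$ spans $T=\Z/4$. Hence
\[
N'=(\Z/4\oplus\Z/8\oplus\Z/32)/\langle(-1,1,2)\rangle\cong\Z/4\oplus\Z/16.
\]
So $N\cong\Z/2\oplus\Z/4\oplus\Z/16$. The summand $S$ was found from $G$ modulo $4$, without using the moduli $8$ and $32$.

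For \texttt{Compress}, take $P=(23,-8)$ and $W=(0,1)$, and use the base $X=4$ for illustration. Then $U/\langle w\rangle=\Z/23$ is spanned by the first generator, whose coordinate is $8/23$. We have $23=3+X+X^2$, and the fractional parts are $8/23$, $9/23$ and $13/23$. The new relations are
\[
4h_0-h_1=w,\qquad4h_1-h_2=w,\qquad3h_0+h_1+h_2=2w.
\]
Eliminating $h_1$ and $h_2$ gives back $23h_0=8w$.

\section{Correctness of the algorithm}\label{corr}

We begin with \texttt{Split}.

\begin{lemma}\label{split}
The matrices in \eqref{CG} exist over $R$, and \eqref{iso} is an isomorphism $N\to S\oplus N'$. The chain $T$ has at most $r$ blocks, and $m^3T=0$.
\end{lemma}

\begin{proof}
Let $\Lambda\subseteq R^r$ be the lattice spanned by the columns of $[G\mid m^2I]$. The rows of $K$ are a basis of $\{y\in\K^r:y\Lambda\subseteq m^2R\}$. By duality, the columns of $C=m^2K^{-1}$ are a basis of $\Lambda$. So $C$ has entries in $R$, and $\Phi$ exists. The matrix $G'$ has entries in $R$ by the choice of $K$, and $CG'=G$.

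Multiplying the relations $(g_i,C_i)$ by $mK$ gives the relations $m^3\gamma_i$. Therefore
\begin{equation}\label{N0}
N_0=(L\oplus R^r)/\langle(g_i,C_i)\rangle.
\end{equation}
Define
\[
\iota:N_0\to N,\quad(l,y)\mapsto(l,yG'),\qquad\qquad
\varphi:N\to S,\quad(l,u)\mapsto\pi_S(l,u\Phi).
\]
The map $\iota$ is well defined because $CG'=G$. The map $\varphi$ is well defined because $mS=0$, $m\mid e_j$ and $G\Phi\equiv C\pmod m$.

We claim that $\varphi\iota$ is the identity on $S$. Let $(l,y)$ represent an element of $S$. It is killed by $m$, so \eqref{N0} gives $my=vC$ for some $v\in R^r$. Then
\[
my(G'\Phi-I)=v(G\Phi-C)\equiv0\pmod{m^2}.
\]
Thus $yG'\Phi\equiv y\pmod m$, and $\varphi\iota(l,y)=\pi_S(l,y)$, as claimed.

It follows that $\varphi$ and the quotient map give an isomorphism $N\to S\oplus N/\iota(S)$. Eliminating the $\gamma_i$ shows that $N=(N_0\oplus E)/\langle(-\gamma_i,G'_i)\rangle$. Dividing this presentation by $S$ gives $N/\iota(S)=N'$, and the isomorphism is \eqref{iso}.

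Finally, $m^3N_0=0$, and $mN_0$ is generated by the $r$ elements $m\gamma_i$. The least number of generators of $mN_0$ is the number of blocks of $T$.
\end{proof}

In \texttt{Quotient}, both recursive calls therefore have at most $\lceil\nu/2\rceil+r\le3\nu/4$ blocks, and $r$ relations. By induction, the procedure terminates and is correct.

The next two lemmas show that \texttt{MakeBox} meets the requirements of \texttt{Compress}. We assume that the children of $t$ have correct boxes satisfying Lemma~\ref{box}(a). Then $c\le9k$, and counting generators and relations gives $c-r=\rho_t$. As $L$ is torsion, the rows of $G$ are independent.

\begin{lemma}\label{frame}
With probability at least $1-k/\eta$, the rows of $W$ form a frame of $M_t$ in which the coordinates of $B_t$ have absolute value at most $2k$.
\end{lemma}

\begin{proof}
Among the elements of $B_t$, choose a basis of $M_t\otimes\K$ of largest absolute determinant. Let $Y$ be the coordinate matrix of $B_t$ in this basis. It contains the rows of the identity matrix, and by Cramer's rule its entries have absolute value at most $1$.

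Fix all rows of $W$ except row $i$. Choose a nonzero column vector $y_i$ annihilated by the other rows of $WY$, scaled so that an entry of largest absolute value equals $1$. Some entry of $Yy_i$ equals $1$. Hence, whatever the other entries of row $i$ of $W$ are, at most one value of the corresponding entry gives $|(WYy_i)_i|<1/2$.

So, with probability at least $1-\rho_t/\eta$, the matrix $WY[y_1\cdots y_{\rho_t}]$ is diagonal with diagonal entries of absolute value at least $1/2$. Then the entries of $(WY)^{-1}$ have absolute value at most $2$. The coordinates of $B_t$ in the new frame are the rows of $Y(WY)^{-1}$.
\end{proof}

\begin{lemma}\label{few}
If $W$ is a frame, the module $N'$ in step {\rm(3)} satisfies $\dim N'/pN'\le2k$ for every prime $p$.
\end{lemma}

\begin{proof}
Let $d_1,\dots,d_r$ be the invariant factors of $G$. The torsion of $\coker G$ embeds in $\coker\stack GW$, so at most $k$ of the $d_i$ fail to divide $m'$.

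The columns of $C$ and those of $[G\mid m^2I]$ span the same lattice. Hence $C$ has invariant factors $\gcd(d_i,m^2)$, and $m'\coker C$ is generated by $k$ elements. Now $\coker C$ is the quotient of $N_0$ by the image of $L$, and $m/m'$ kills $L$. So $mN_0$ is generated by $k$ elements, which means that $T$ has at most $k$ blocks.

Write $N=M_t$. If $p\nmid m$, then $L/pL=0$, so
\[
\dim N'/pN'\le\dim N/pN=\rho_t+\#\{i:p\mid d_i\}\le2k.
\]
If $p\mid m$, the columns of $G$ and of $C$ span the same space modulo $p$. The relations $(g_i,G_i)$ and the relations $(g_i,C_i)$ then have equal rank modulo $p$, so
\[
\dim N/pN=\dim N_0/pN_0+c-r.
\]
Subtracting $\dim S/pS$ gives $\dim N'/pN'=\dim T/pT+\rho_t\le2k$.
\end{proof}

In particular, $N'/\langle w\rangle$ has at most $2k$ nonunit invariant factors. The presentation of $N'$ has $\rho_t$ more generators than relations, and $N'$ has rank $\rho_t$. Appending $W$ therefore makes it square and nonsingular. By \eqref{iso}, the elements of $B_t$ are still generators of this presentation. So \texttt{Compress} applies.

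\begin{lemma}\label{compress}
\texttt{Compress} returns a presentation of $U$ with independent relations and at most $4k$ generators, whose coordinates have absolute value at most $1$. The marked elements are rewritten correctly. All coefficients have absolute value at most $5k|X|$.
\end{lemma}

\begin{proof}
We have $J_i\le1+(\log|s_i|)/\lambda$, so $\sum_iJ_i\le3k$. The coordinates of $u\in R^c$ are the last $\rho$ entries of $uD^{-1}$, where $c$ is now the order of $D$. By Lemma~\ref{twosided}, they are congruent to $\sum_i(uV)_iz_i/s_i$ modulo $R^\rho$.

Choose an element of $U$ whose class in $U/\langle w\rangle=\bigoplus R/(s_i)$ is $X^j$ times the $i$th generator. After adding a suitable element of $\langle w\rangle$, it has coordinates exactly $f_{ij}$. Call it $h_{ij}$.

The left sides of \eqref{newrel} vanish modulo $\langle w\rangle$. So does the difference between a marked generator and $\sum v_{ij}h_{ij}$. An element of $\langle w\rangle$ has coordinates in $R$ and is determined by them. This proves that \eqref{newrel} and \eqref{newmark} hold in $U$, with coefficients in $R$. These coefficients have absolute value at most $2k+3k|X|\le5k|X|$.

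Let $\widehat U$ be the module presented by \eqref{newrel}. The natural map $\widehat U\to U$ is an isomorphism modulo $\langle w\rangle$, since setting $w=0$ in \eqref{newrel} presents $\bigoplus R/(s_i)$. It is also an isomorphism on $\langle w\rangle$, since $w$ is independent in $U$. Hence it is an isomorphism. There are $\rho$ more generators than relations, so the relations are independent.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{box}]
By a union bound, we may assume that the event of Lemma~\ref{frame} occurs at all nodes. Correctness and part (a) follow by induction from Lemmas~\ref{split}--\ref{compress}. Note that $w_t$ differs from the rows of $W$ only by torsion elements, which affect neither coordinates nor the index~\eqref{index}.

For (b), consider $M_{t_1}\oplus M_{t_2}\oplus R^{B_t}$. It has rank at most $3k$, and its quotient by the frame $(w_{t_1},w_{t_2},B_t)$ has size $\Delta_{t_1}\Delta_{t_2}$. The relations of $t$ and the rows of $W$ form a second frame, whose quotient has size $\Delta_t$. By (a), the coordinates of the second frame have absolute value $2^{O(\ell)}$. Equation~\eqref{index} gives
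\[
\log\Delta_t\le\log\Delta_{t_1}+\log\Delta_{t_2}+O(k\ell),
\]
and (b) follows.

For (c), note that $\coker\stack GW$ is a quotient of $M_t/\langle W\rangle$. Hence $\log|m'|\le(\log\Delta_t)/k=O(n_t\ell)$. The exponent of $L_t$ divides $m$, and $m$ divides $m'$ times the exponents of $L_{t_1}$ and $L_{t_2}$. Summing over the $O(\log n)$ levels of the subtree gives
\begin{equation}\label{mlen}
\len m=\Ot(n_t\ell).
\end{equation}
Finally, $|\det D|\le\Delta_t$ in the call to \texttt{Compress}, so $\lambda=O(n_t\ell)$. Lemma~\ref{compress} gives the remaining bounds.
\end{proof}

At the root, $\rho_t=0$ and $M_t$ is the cokernel of the whole presentation. With Lemma~\ref{reduce}, this proves that \texttt{SmithDiagonal} is correct with the stated probability.

\section{Running time of the algorithm}\label{time}

A comparator of \texttt{Sort} preserves the product of the moduli, and the network has polylogarithmic depth. So sorting a module $H$ with $q$ marked elements takes time $\Ot((q+1)\log|H|)$.

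For a chain $H$ with exponent $s$, define its \emph{weight}
\[
\mu_r(H)=\log|H|+r\log|s|.
\]
Cut the blocks of $H$ into consecutive groups of $r$, of which only the last may be smaller. The largest modulus of a group divides every modulus of the next group. Consequently,
\begin{equation}\label{groups}
\sum_{\text{groups}}\len(\text{largest modulus of the group})=O(\mu_r(H)/r).
\end{equation}

\begin{lemma}\label{qtime}
On a nonzero chain $H$ with $r$ relations and at most $r$ marked elements, \texttt{Quotient} takes time $\Ot(r^{\omega-1}\mu_r(H))$.
\end{lemma}

\begin{proof}
The recursion has logarithmic depth. Each level adds at most $r$ marked elements, so every call has $\Ot(r)$ of them. We first show that a call with $\nu\ge1$ blocks and weight $\mu$ costs $\Ot(r^{\omega-1}\mu)$, apart from its recursive calls.

For $\nu\le8r$ this is Fact~\ref{mod}. Otherwise $m$ divides at least half of the moduli, so
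\begin{equation}\label{median}
\log|m|\le2\mu/\nu.
\end{equation}
Fact~\ref{mod} gives $K$. We need $C$ only modulo $m^3$, and any solution of $\widetilde CK\equiv m^2I\pmod{m^5}$ serves: multiplying on the right by $C$ shows that $\widetilde C\equiv C\pmod{m^3}$. Fact~\ref{mod} then gives $\Phi$. These steps cost $\Ot(r\mu+\nu r^{\omega-1}\len m)$, which is within the bound by \eqref{median}.

To evaluate \eqref{iso}, we multiply the marked vectors $u$ by $\Phi$, and then by the matrix with rows $\pi_S\gamma_i$. Both products are taken modulo $m$ and obey the same bound. We compute $KG$ in groups of $r$ columns, which costs $\Ot(r^{\omega-1}\mu)$ by \eqref{groups}. The sorts cost $\Ot(r\mu)$.

It remains to add up the weights. Let $s$ be the exponent of the input. By Lemma~\ref{split}, the two recursive calls have weights
\[
\mu_1=\log|L|+6r\log|m|,\qquad\mu_2\le\log|E|+r\log|s|+6r\log|m|.
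\]
By \eqref{median}, $\mu_1+\mu_2\le(1+24r/\nu)\mu$. Along any path of the recursion, the numbers $\nu$ at the splitting calls exceed $8r$ and shrink by a factor of at least $4/3$. The product of the factors $1+24r/\nu$ along the path is thus at most $e^{12}$. Hence the weights at each depth sum to $O(\mu_r(H))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (running time)]
Consider \texttt{MakeBox} at a node $t$, and put $\beta=n_t\ell$. By Lemma~\ref{box} and \eqref{mlen}, every chain formed in its four steps has weight $\mu_k=\Ot(k\beta)$. Every dense presentation has order $O(k)$ and length $\Ot(\beta)$.

In step (1), the chain $L$ has at most $kn_t$ blocks, since the subtree has at most that many generators. We perform the substitution in groups of $k$ blocks. By \eqref{groups}, this costs $\Ot(k^\omega(n_t\ell+\beta))=\Ot(k^\omega\beta)$. Step (2) has the same cost by Fact~\ref{massager}. So does step (3), by Fact~\ref{mod} and Lemma~\ref{qtime}, if we pad the call to \texttt{Quotient} with zero relations until it has $9k$ of them.

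In step (4), Lemma~\ref{twosided} costs $\Ot(k^\omega\beta)$. The vectors $Xf_{ij}-f_{i,j+1}$ are the base-$X$ digits of the quotient of $X^{J_i-1}z_i$ by $s_i$. All of them are found in time $\Ot(k^2\beta)$. Starting from $f_{i0}=z_i/s_i$, they give all $f_{ij}$ modulo $Q$ in $O(k^2)$ further operations modulo $Q$. Inverting $D$ modulo $Q$ gives the vectors $\tau$. One matrix product modulo $Q$ then gives the remaining coefficients. Here $\len Q=O(\beta)$.

Thus node $t$ costs $\Ot(k^\omega n_t\ell)$. The tree has logarithmic depth, so $\sum_tn_t=\Ot(1+n/k)$, and the total is $\Ot(k^{\omega-1}nb)$. Lemma~\ref{reduce} enlarges the width and the number of runs by logarithmic factors only. We restart any Las Vegas call that exceeds twice its expected time bound, at most $O(\log\eta)$ times. We also stop if the overall bound is exceeded. This makes the bound worst-case and adds a negligible failure probability.
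\end{proof}

\appendix
\section{Proof of Lemma~\ref{reduce}}\label{appA}

Auxiliary variables are used to localize a matrix in~\cite{AY,Fomin}. Random modification followed by gcds is a standard device for Smith forms~\cite{Gie01,EGV}. Here the random relations must also preserve the width.

\medskip\noindent\textbf{Step 1: a tree presentation.}
Increase $k$, if necessary, so that $k\ge\log\eta$. Convert $\mathcal T$ into a nice tree decomposition with $O(n)$ nodes~\cite[Lemma~1]{FHT}. Cut this binary tree, bottom-up, into connected pieces with between $k$ and $2k$ nodes, except that the root piece may be smaller. Contract each piece. Each node forgets at most one vertex, so the new bags have size $O(k)$.

The tree contraction of~\cite{BH} now gives a binary decomposition of depth $O(\log n)$ with $O(1+n/k)$ nodes. Each of its bags lies in a union of three old ones.

Assign each nonzero entry to a bag containing its row and column. Give each node a generator for every vertex of its bag. For a column, add relations identifying its copies at adjacent nodes. For a row, make its generator at $t$ equal to the sum of its generators at the children of $t$, plus the terms of that row assigned to $t$. Set its topmost generator to zero.

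Eliminating the copies and partial sums gives back $\coker A$. We have obtained a tree presentation of width $O(k)$, and we rename this width $k$.

\medskip\noindent\textbf{Step 2: removing the free part.}
Process the nodes bottom-up. Each nonroot node will receive new generators, called \emph{probes}. At $t$, call $B_t$ and the probes of the children \emph{active}. Let $M_t^-$ be the module of the subtree, including all additions at proper descendants, and let $r_t$ be its rank.

Put $a_t=\max\{r_t-2k,0\}$ at a nonroot node, and $a_t=r_t$ at the root. Add $a_t$ random combinations of the active elements as new relations, and call the quotient $M_t^+$. At a nonroot node, also add $16k$ probes, each defined by a relation to equal a random combination of the active elements. The probes do not change the module.

Fix a prime $p$. For a module $M$, let $\overline M$ be its free quotient localized at $p$. We claim that, except with probability $O(n/\eta)$, the following hold at every nonroot node:
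\begin{itemize}
\item[(i)] the $a_t$ new relations are independent modulo $p$ in $\overline{M_t^-/\langle B_t\rangle}$;
\item[(ii)] the probes of $t$ generate $\overline{M_t^+}$.
\end{itemize}
Suppose that they hold below $t$. Then $r_t\le5k$, and the active elements generate $\overline{M_t^-}$. A random combination of a spanning set over $R/(p)$ lies in a fixed subspace of codimension $d$ with probability at most $2^{-d}$. To see this, fix all coefficients except those of $d$ vectors independent modulo the subspace.

If $a_t>0$, the module in (i) has rank at least $a_t+k$. So (i) fails with probability at most $\sum_{d>k}2^{-d}=2^{-k}$. Given (i), the module in (ii) has rank at most $2k$. Until the probes span it modulo $p$, each enlarges their span with probability at least $1/2$. By Hoeffding's inequality, (ii) fails with probability at most $2^{-k}$. Since $2^{-k}\le1/\eta$, the claim follows.

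Let $R_p$ be the localization of $R$ at $p$. By (i), there are homomorphisms $M_t^-\to R_p$ that vanish on $B_t$ and are dual to the $a_t$ new relations. They extend by zero to the current module of any larger subtree, including the whole tree. After localization at $p$, the new relations therefore span a free direct summand of each such module. Adding them does not change its $p$-torsion.

At the root, the new relations form a frame with probability at least $1-5k/\eta$. They form a basis of $\overline{M_t^-}$ with probability at least $\prod_{d\ge1}(1-2^{-d})>0.28$.

Let $H$ be the torsion of the original module, and let $H'$ be the final module. We have shown two things.
\begin{itemize}
\item[(A)] Except with probability $O((n+k)/\eta)$, the added relations are independent modulo the old ones, and $H'$ is torsion. Then $H$ embeds in $H'$, the original free rank is $\sum_ta_t$, and the new width is $O(k)$.
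\item[(B)] For each fixed prime $p$, the $p$-parts of $H$ and $H'$ are isomorphic with probability at least $1/4$.
\end{itemize}

To find the ranks $r_t$, choose a random prime $q$ at the start. The torsion of each original subtree module has size bounded by a minor of polynomial length. With high probability, none of these modules has $q$-torsion. By the claim with $p=q$, neither has any $M_t^-$, so $r_t=\dim M_t^-/qM_t^-$. We maintain the coordinates of $B_t$ and of the probes in a basis of $M_t^+/qM_t^+$. This takes one elimination of order $O(k)$ over $R/(q)$ per node.

\medskip\noindent\textbf{Step 3: a square matrix.}
Step 2 produces a matrix with independent columns. Transpose it, and move each relation of a nonroot node to the parent. The result is a tree presentation of width $O(k)$, with independent rows and the same nonzero invariant factors. Apply Step 2 again. By (A), the outcome is square and nonsingular, and $H$ embeds in its cokernel. By (B), the two agree at any fixed prime with probability at least $1/16$.

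Repeat the construction independently. List the invariant factors of each outcome from the largest down, padding with ones. Each list is termwise divisible by the list of $H$. The determinant of the first outcome has only polynomially many prime factors. After $O(\log(nb))$ further trials, with high probability, each of these primes has had a trial that agrees with $H$ there.

The termwise gcd of the lists is then the list of $H$. Together with the free rank from (A), this determines the Smith form of $A$. For $c_0$ large enough, the total failure probability is at most $1/(2n)$. \qed

\section{Proof of Lemma~\ref{twosided}}\label{appB}

In this proof, elements of modules are column vectors. We reorder the invariant factors so that $s_{i+1}\mid s_i$, and put $s_i=1$ for $i>c$. Let
\[
H=\bigoplus_{i\le c}R/(s_i),\qquad\sigma=\sum_{i\le c}\len s_i=\Ot(c\beta).
\]
Then $\len s_i\le\sigma/i$ for $i\le c$.

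The matrix $Y=DV\Sigma^{-1}$ has entries in $R$ and length $O(\beta+\log c)$. The pairing $(u,y)\mapsto uD^{-1}y$ identifies $R^c/DR^c$ with $\operatorname{Hom}(\coker D,\K/R)$. Column $i$ of $Y$ corresponds to the character $u\mapsto(uV)_i/s_i$. These characters form the dual basis, so $Y$ induces an isomorphism $H\to R^c/DR^c$.

Fact~\ref{massager}, applied to $D^{\mathsf T}$, gives a matrix $V'$ inducing an isomorphism $R^c/DR^c\to H$. Hence $\Psi=V'Y$ is an automorphism of $H$. It suffices to solve $\Psi Z=V'$ in $H$. Indeed, we then have $YZ-I\in DR^{c\times c}$, and multiplying by $D^{-1}$ gives the lemma.

To compute $DV$ and $V'Y$, cut the columns of $V$ and the rows of $V'$ into $O(c)$ digit vectors of length $O(\beta+\log c)$. Both products then take time $\Ot(c^\omega\beta)$.

Write $H[a]=\{h\in H:ah=0\}$. We solve the $c$ systems together in rounds $j=1,2,4,\dots\le c$. Round $j$ starts with residuals in $H[s_j]$ and ends with residuals in $H[s_{2j}]$. The first condition holds initially, and the last round leaves zero residuals.

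Put $d_i=s_i/s_{\max(i,j)}$. Dividing coordinate $i$ by $d_i$ identifies $H[s_j]$ with $\bigoplus_iR/(s_{\max(i,j)})$. In these coordinates, $\Psi$ has entries $\Psi_{ii'}d_{i'}/d_i$. They lie in $R$ because $\Psi$ preserves $H[s_j]$. Rescaling the matrix and the residuals costs $\Ot(c\sigma)$.

The quotient $H[s_j]/H[s_{2j}]$ involves only the first $2j$ coordinates, with moduli dividing $s_j$. On this quotient $\Psi$ induces an automorphism. We scale the corresponding equations to the common modulus $s_j$ and solve them by Fact~\ref{mod}. For all $c$ right-hand sides this costs
\[
\Ot\bigl((c/j)\cdot j^\omega\cdot\sigma/j\bigr)\subseteq\Ot(c^{\omega-1}\sigma).
\]

The corrections are supported on the first $2j$ coordinates. We subtract their images under $\Psi$ from the residuals. The first $2j$ rows of this product are computed modulo $s_j$. For $i=2j,4j,\dots$, rows $i+1$ to $2i$ are computed modulo $s_i$. Each of these logarithmically many products costs $\Ot(c^{\omega-1}\sigma)$. There are $O(\log c)$ rounds, so the total time is $\Ot(c^\omega\beta)$. \qed

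\end{document}
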